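\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumitem,geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Fpbar}{\overline{\mathbb{F}}_p}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\spec}{\mathrm{Spec}}
\newcommand{\dep}{\mathrm{dep}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\sw}{\mathrm{sw}}
\newcommand{\dv}{\mathrm{div}}
\DeclareMathOperator{\codim}{codim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
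\newtheorem{notation}[theorem]{Notation}
\newtheorem{cons}[theorem]{Construction}
\newtheorem*{convention*}{Conventions}

\begin{document}

\title{The moduli space of perverse sheaves on a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct moduli spaces of \'etale perverse sheaves. For a finite coefficient
field of characteristic $\ell$, the perverse sheaves of bounded generic rank and
given Euler characteristic on a projective curve have a projective coarse moduli
space, in every characteristic other than $\ell$ and in mixed characteristic.
Neither a stability condition nor a restriction on wild ramification is needed.
The analogous statement for surfaces is false.

The polarization comes from a height, assembled from the conductors of a sheaf,
which we show to be conserved under specialization. As applications, we prove
that the branch class of a family of stable maps degenerating a cover of $\PP^1$
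is semiample over $\ZZ$, and that bounds on wild ramification along the special
fiber cut out affinoid domains in the $p$-adic moduli space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the representability of a stack of \'etale sheaves.

Bhatt and Mathew proved that constructible complexes satisfy descent for the
arc-topology, and that a map of perfect schemes is an arc-cover exactly when it
is a universally effective epimorphism \cite[Theorems 5.13 and 5.17]{BM}. So
constructible complexes glue as well as morphisms of perfect schemes do. Hansen
and Scholze then showed that universally locally acyclic complexes satisfy the
valuative criterion of properness \cite{HS}. Together these results say that the
\'etale sheaves on a fixed variety behave like the points of a proper scheme, and
one may ask whether there is such a scheme.

We show that for perverse sheaves on a curve there is, and that it is projective
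over $\ZZ[1/\ell]$. In characteristic zero it is a finite cover of the space of
divisors on the curve. In characteristic $p$ a sheaf can vary while its
singularities stay fixed, its generic rank can drop in a limit, and a nonzero
sheaf can specialize to zero. The existence of the moduli space then depends on a
numerical identity which is special to curves: for surfaces, descent and the
valuative criterion still hold, but there is no moduli space.

\subsection{Families of perverse sheaves}

Fix a finite field $\Lambda$ of characteristic $\ell$. Let $S$ be a separated
scheme of finite type over $\ZZ[1/\ell]$, and let $q\colon X\to\PP^1_S$ be a
finite morphism. Every projective curve over a field of characteristic $\neq\ell$,
singular or not, is a base change of such an $X$. The basic case is
$X=\PP^1_{\ZZ[1/\ell]}$.

\begin{definition}[The moduli problem]\label{def:moduli}
\begin{enumerate}
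\item A \emph{family of perverse sheaves} over an $S$-scheme $T$ is a complex
$F\in D^b_c(X_T,\Lambda)$ which is universally locally acyclic (ULA) over $T$ and
has perverse geometric fibers.
\item The \emph{rank} $\rk(F)$ of a perverse sheaf $F$ on a geometric fiber of
$X$ is the generic rank of $\mathcal{H}^{-1}(q_*F)$. For integers $r,\chi$, we
let $\sM_X(r,\chi)(T)$ be the groupoid of families over $T$ whose geometric fibers
have rank $\leq r$ and Euler characteristic $\chi$.
\item A \emph{coarse moduli space} for $\sM_X(r,\chi)$ is a separated $S$-scheme
$M$ of finite type together with an isomorphism between the arc-sheafifications
of $T\mapsto M(T)$ and $T\mapsto\pi_0\sM_X(r,\chi)(T)$, on $S$-schemes of finite
type.
\end{enumerate}
\end{definition}

The families in (1) are those of \cite{HS}. In (3), the arc-topology is the
$h$-topology, because the schemes are noetherian \cite[Proposition 2.6]{BM}.
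Concretely, the geometric points of $M$ are the isomorphism classes of perverse
sheaves, and a family over $T$ gives a morphism to $M$ after replacing $T$ by a
universally homeomorphic scheme. The space $M$ is unique up to universal
homeomorphism. One cannot ask for more, since \'etale sheaves do not see universal
homeomorphisms.

A perverse sheaf $F$ on $\PP^1$ has at each point $x$ a total dimension
$a_x(F)\geq0$, recalled in \S\ref{ss:recall}. Put $\dv(F)=\sum_xa_x(F)\,x$. In
characteristic zero this divisor varies algebraically in families. The next
example shows that it does not do so in general.

\begin{example}\label{ex:intro}
In characteristic $p$, let $\psi\colon\mathbb{F}_p\to\Lambda^\times$ be a
nontrivial character, and let $F_c$ be the extension by zero to $\PP^1$ of the
Artin--Schreier sheaf $\sL_\psi(c/x)[1]$. The sheaves $F_c$ with $c\neq0$ are
pairwise nonisomorphic. They all have rank $1$, Euler characteristic $0$ and the
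same divisor. The limit of $F_c$ as $c\to\infty$ is the zero sheaf
(Example~\ref{ex:cone}).
\end{example}

\subsection{Projectivity}

Our main result is the following.

\begin{theorem}[Projectivity of the moduli space, Theorem~\ref{thm:main}]
\label{thm:intro}
For all $r$ and $\chi$, the stack $\sM_X(r,\chi)$ has a coarse moduli space
$M_X(r,\chi)$ which is projective over $S$.
\end{theorem}

The polarization has a description in terms of ramification. Let $B$ be a smooth
projective curve over $\Fpbar$, and let $F$ be a perverse sheaf on $\PP^1$ over an
algebraic closure of its function field. After a finite extension of $B$, each
singular point $x$ of $F$ is a map $B\to\PP^1$. Each $b\in B$ gives a rational
number $\dep_b(F)\geq0$, the \emph{depth}, which measures the wild ramification of
$F$ along $\PP^1\times\{b\}$ that survives every extension of $B$. The
\emph{height} of $F$ is
\[ h(F)=\sum_xa_x(F)\deg(x)+\sum_{b\in B}\dep_b(F). \]

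\begin{theorem}[The conductor bundle, Theorems~\ref{thm:conservation}
and~\ref{thm:main}]\label{thm:introL}
There is an ample $\QQ$-line bundle $\sL$ on $M_{\PP^1}(r,\chi)$ whose degree on
any family $F$ over a curve $B$ as above is $h(F)$. Over $\QQ$, the map $\dv$ is a
finite morphism to $\bigsqcup_N\mathrm{Sym}^N\PP^1=\bigsqcup_N\PP^N$, and $\sL$
is the pullback of $\sO(1)$.
\end{theorem}

Neither of the two sums in $h$ is preserved when $B$ degenerates inside the moduli
space, but their total is. To see this we use Artin's induction theorem to reduce
to $F=\pi_*\Lambda[1]$ for a cover $\pi\colon Y\to\PP^1$. In that case $h$ is the
intersection number $\omega\cdot\pi^*\sO(1)$ on a nodal model of $Y$, and this
number is unchanged when a Frobenius is factored out of $\pi$. We then prove a
positivity statement for $h$ and apply Keel's criterion for semiampleness
\cite{Keel}. The plan of representing a sheaf by constructing a line bundle on a
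proper cover and invoking Keel's theorem is taken from the work of Bhatt--Scholze
on the Witt vector affine Grassmannian \cite{BS}. We also rely on theorems of
Koll\'ar \cite{Kol} and Witaszek \cite{Wi1,Wi2}.

\begin{remark}[Limits of the theorem]
Theorem~\ref{thm:intro} does not extend to higher dimensions: it fails for
$\PP^1\times\PP^1$ in characteristic $p$ (Example~\ref{ex:surface}). It is also a
statement about coarse spaces only, as $\sM_X(r,\chi)$ need not be a
Deligne--Mumford stack (Example~\ref{ex:cone}).
\end{remark}

\begin{remark}[Earlier work]
Harbater \cite{Har} constructed ind-affine moduli spaces for $p$-group covers of a
fixed affine curve, and Zhang \cite{Zha} extended this to cyclic-by-$p$ groups.
Tonini--Yasuda \cite{TY1,TY2} studied the local problem, obtaining for an arbitrary
finite group a moduli space up to constructible decomposition. In these spaces the
branch locus is fixed and the cover does not degenerate. Bounds for the invariants
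of sheaves with bounded ramification, in all dimensions, are proved in
\cite{Saw,HT}. The perverse character varieties of \cite{LP} solve a different
problem, in which the stratification is fixed and the coefficients vary.

The depth is a version of the discriminant function of Huber \cite{Hub} and of the
different function of Cohen--Temkin--Trushin \cite{CTT}. The conservation of $h$
is a global counterpart of the formulas of Deligne \cite{Lau} and Kato \cite{Kat}
for vanishing cycles on relative curves.
\end{remark}

\subsection{Consequences for covers of curves}

Theorem~\ref{thm:introL} has consequences whose statements involve only covers. In
characteristic zero, Fantechi--Pandharipande \cite{FP} extended the branch divisor
of a cover of $\PP^1$ to a morphism from the space of stable maps to a projective
space. Abramovich--Oort \cite{AO} used stable maps to compactify Hurwitz spaces in
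mixed characteristic; see also \cite{Mau,AR}. There a limit of covers can have
inseparable components, and then it has no branch divisor. Nevertheless the class
of the branch divisor continues to define a morphism.

\begin{theorem}[The branch class over $\ZZ$, Theorem~\ref{thm:hurwitz}]
Let $Z$ be a normal integral projective scheme over $\ZZ$, and let
$\pi\colon\sY\to\PP^1_Z$ be a family of stable maps whose generic fiber is a finite
separable cover by a smooth curve. Then the Deligne pairing
$\langle\omega_{\sY/Z},\pi^*\sO(1)\rangle$ is semiample.
\end{theorem}

Finally, for a cover of $\PP^1$ over $\overline{\QQ}_p$, the depth of
$\pi_*\Lambda[1]$ is the valuation of the discriminant at the Gauss point. We show
that this function is computed by finitely many regular functions on the moduli
space.

\begin{theorem}[Loci of bounded depth are affinoid, Theorem~\ref{thm:affinoid}]
Let $p\neq\ell$ and $s\in\QQ_{\geq0}$. The perverse sheaves of depth $\leq s$ whose
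singular points lie in the closed unit disc form an affinoid domain in the rigid
space attached to $M_{\PP^1}(r,\chi)_{\QQ_p}$.
\end{theorem}

\begin{convention*}
Outside Theorem~\ref{thm:hurwitz}, all schemes live over $\ZZ[1/\ell]$, and $p$ is
a prime different from $\ell$. Geometric points have algebraically closed fields.
An \emph{alteration} is a projective, surjective, generically finite morphism from
a normal integral scheme. A \emph{nodal family} is a flat projective family of
curves with at worst nodes. We write $\QQ$-line bundles additively.

A \emph{geometric trait} is the valuation ring of an extension of a discrete
valuation to an algebraic closure. Any nontrivial specialization in a noetherian
scheme is the image of the spectrum of a geometric trait.

For a nodal family $f\colon\sY\to Z$, we write $\langle-,-\rangle$ for the Deligne
pairing \cite{Del}. It is bilinear and commutes with base change. It satisfies
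$\langle N,\sO(D)\rangle=\mathrm{Nm}_{D/Z}(N)$ for a relative effective Cartier
divisor $D$, and $\langle N,f^*N'\rangle=N'^{\otimes\deg N}$. When $Z$ is a
projective curve, its degree is the intersection number.
\end{convention*}

\section{Families of perverse sheaves}

In this section we present $\sM_X(r,\chi)$ as the quotient of a projective scheme
by a closed equivalence relation. After some recollections in \S\ref{ss:recall},
we prove boundedness in \S\ref{ss:bounded} and compactify the parameter space in
\S\ref{ss:param}.

\subsection{Local acyclicity and conductors}\label{ss:recall}

We use the following results on a projective, finitely presented morphism $X\to T$.

\begin{theorem}[{Hansen--Scholze \cite[Theorems 1.1, 1.7, 1.9, 1.10,
Proposition 1.8]{HS}}]\label{thm:HS}
\begin{enumerate}
\item ULA complexes on the base changes of $X$ form an arc-stack which commutes
with filtered colimits of rings.
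\item If $T$ is the spectrum of a valuation ring with algebraically closed fraction
field $K$, then restriction from ULA complexes to $D^b_c(X_K,\Lambda)$ is an
equivalence. Its inverse is the direct image.
\item There is a $t$-structure on $D^b_c(X,\Lambda)$ which induces the perverse
$t$-structure on every geometric fiber. Its truncation functors preserve ULA
complexes.
\item If $T$ is normal and integral, then restriction of families of perverse
sheaves to the generic fiber is fully faithful.
\end{enumerate}
\end{theorem}

By (2), the special fiber of a ULA complex over a geometric trait is the complex of
nearby cycles $\Psi F$ of its generic fiber $F$.

\begin{notation}
Let $K$ be an algebraically closed field and $F$ a perverse sheaf on $\PP^1_K$. We
write $V=V(F)$ for the generic stalk of $\mathcal{H}^{-1}(F)$, a representation of
the absolute Galois group of the function field. For $x\in\PP^1(K)$, the
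\emph{total dimension} is
\[ a_x(F)=\dim V+\sw_x(V)+\chi(F_x). \]
A \emph{cover} is a finite separable map $\pi\colon Y\to\PP^1_K$ from a smooth
connected curve.
\end{notation}

Let $\pi\colon Y\to\PP^1_K$ be the Galois cover whose group $G$ is the image of the
monodromy on $V$, and let $G_i$ be the ramification groups at a point over $x$. As
$\mathcal{H}^{-1}(F)_x\subset V^{G_0}$, we have
\[ a_x(F)=\sum_{i\geq0}\frac{\codim V^{G_i}}{[G_0:G_i]}
+\dim\bigl(V^{G_0}/\mathcal{H}^{-1}(F)_x\bigr)+\dim\mathcal{H}^0(F)_x . \]
Thus $a_x(F)\geq0$, with equality exactly when $F[-1]$ is a local system near $x$.
We call $x$ \emph{singular} if $a_x(F)>0$. Since $V$ is faithful, comparing this
formula for $F$ and for $\pi_*\Lambda[1]$ term by term gives
\begin{equation}\label{eq:faithful}
a_x(\pi_*\Lambda[1])\leq|G|\,a_x(F).
\end{equation}
The Grothendieck--Ogg--Shafarevich formula reads
\begin{equation}\label{eq:GOS}
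\textstyle\sum_xa_x(F)=\chi(\PP^1,F)+2\,\rk(F).
\end{equation}

\begin{lemma}\label{lem:generic}
Let $\sO$ be a geometric trait with fraction field $K$, and let $I$ be an inertia
group of the Gauss valuation on the function field of $\PP^1_K$. Then $I$ is
pro-$p$ if the residue characteristic is $p$, and trivial if it is zero. For a
perverse sheaf $F$ on $\PP^1_K$, we have $V(\Psi F)=V(F)^I$.
\end{lemma}

\begin{proof}
The value group is divisible, so $I$ has no tame quotient. The local ring of
$\PP^1_\sO$ at the generic point of the special fiber is the Gauss valuation ring.
The stalk of $\Psi F$ there is therefore $R\Gamma(I,V(F))[1]=V(F)^I[1]$.
\end{proof}

Consider a ULA complex over an irreducible noetherian base whose geometric generic
fiber is perverse, of rank $\leq r$ and Euler characteristic $\chi$. Then all its
geometric fibers have these properties, by Theorem~\ref{thm:HS}(2) and (3),
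Lemma~\ref{lem:generic} and proper base change. We use this without comment below.

\subsection{Boundedness}\label{ss:bounded}

\begin{definition}
A collection of complexes on geometric fibers of $X\to S$ is \emph{bounded} if there
are an $S$-scheme $T$ of finite type and an $A\in D^b_c(X_T,\Lambda)$ such that
each member of the collection, defined over a field $K$, is isomorphic to $A_t$ for
some $S$-morphism $t\colon\spec(K)\to T$.
\end{definition}

\begin{lemma}\label{lem:homs}
Let $T$ be an integral $S$-scheme of finite type, and let
$A,A'\in D^b_c(X_T,\Lambda)$. After replacing $T$ by a nonempty integral \'etale
$T$-scheme, $A$ is ULA, and there are finitely many morphisms $A\to A'$ which
induce all the morphisms $A_t\to A'_t$, for every geometric point $t$.
\end{lemma}

\begin{proof}
By \cite[Th.~finitude, 1.9, 2.10, 2.13]{SGA45} we may shrink $T$ so that $A$ is
ULA, and so that the direct image to $T$ of $R\mathcal{H}om(A,A')$ commutes with
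base change and has lisse cohomology. The finitely many morphisms at the geometric
generic point spread out over an \'etale neighborhood. They give sections of the
lisse sheaf $\mathcal{H}^0$ which exhaust one stalk, hence every stalk.
\end{proof}

By noetherian induction, the cones of all morphisms between members of two bounded
collections form a bounded collection. Boundedness is also preserved by $q^*$,
$q_*$ and ${}^p\mathcal{H}^0$, the last by Theorem~\ref{thm:HS}(3). In particular
it is preserved by cokernels of maps of perverse sheaves.

\begin{proposition}\label{prop:bounded}
The perverse sheaves of rank $\leq r$ and Euler characteristic $\chi$ on the
geometric fibers of $X$ form a bounded collection. On a given geometric fiber,
$q_*F$ determines $F$ up to finitely many isomorphism classes.
\end{proposition}

\begin{proof}
Suppose first that $X=\PP^1_S$. Let $i\colon\Sigma\to\PP^1$ be the singular set of
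$F$, let $j$ be the complementary open immersion, and let $\pi\colon Y\to\PP^1$ and
$G\subset\mathrm{GL}_r(\Lambda)$ be as above. By \eqref{eq:faithful} and
\eqref{eq:GOS}, the cardinality of $\Sigma$ and the genus of $Y$ are bounded in
terms of $r$, $\chi$ and $\Lambda$. So the pairs $(\pi,\Sigma)$ vary in a family of
finite type, and the sheaves $E=j_!j^*\pi_*\Lambda[1]$ are bounded. A presentation
$\Lambda[G]^{r|G|}\to\Lambda[G]^r\to V(F)\to0$ exhibits $j_!j^*F$ as the cokernel of
a map $E^{r|G|}\to E^r$. Finally, $F$ is the cone of a map
$i_*i^*F[-1]\to j_!j^*F$. The complexes $i_*i^*F$ are bounded, since their stalks
have dimension $\leq r$ in degree $-1$ and $\leq a_x(F)$ in degree $0$.

In general, $q_*$ is exact and faithful on perverse sheaves, with left adjoint
${}^pq^*={}^p\mathcal{H}^0q^*$. Hence the counit ${}^pq^*q_*F\to F$ is surjective.
A perverse sheaf has finitely many quotients, because it has finite length and all
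Hom sets are finite. This proves the second assertion. Let $F'$ be the kernel of
the counit. Then $q_*F'$ is a subobject of a member of a bounded collection. As
$\rk$ and $\sum_xa_x$ are additive and nonnegative, the sheaves $q_*F'$ have
finitely many possible ranks and Euler characteristics, so they are bounded by the
first paragraph. We conclude by writing $F$ as the cokernel of
${}^pq^*q_*F'\to{}^pq^*q_*F$.
\end{proof}

\subsection{Projective parameter spaces}\label{ss:param}

\begin{lemma}\label{lem:closed}
Let $F,F'$ be families of perverse sheaves over an $S$-scheme $T$ of finite type.
The set of points where their geometric fibers are isomorphic is closed.
\end{lemma}

\begin{proof}
The set is stable under specialization by Theorem~\ref{thm:HS}(2). By noetherian
induction, it remains to see that if $T$ is integral and the set misses the generic
point, then it misses a dense open subset. Apply Lemma~\ref{lem:homs}. The cone of
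each of the finitely many morphisms has nonzero generic fiber, so it has nonzero
fibers over a dense open subset.
\end{proof}

\begin{lemma}\label{lem:extend}
Let $T$ be an integral projective $S$-scheme, and let $K$ be an algebraic closure of
its function field. Every perverse sheaf $F$ on $X_K$ extends to a family over an
alteration of $T$.
\end{lemma}

\begin{proof}
Let $\sO\subset K$ be a valuation ring with center in an affine open $U\subset T$.
By Theorem~\ref{thm:HS}(1) and (2), $F$ extends to a family over a normal, finitely
generated $\Gamma(U,\sO_T)$-subalgebra of $\sO$. The Riemann--Zariski space of $K$
over $T$ is quasi-compact. So there are finitely many such algebras $A_i$ with the
property that every valuation ring centered on $T$ contains one of them.

Choose a finite extension $K'\subset K$ of the function field which contains the
$A_i$, and over which $F$ and its identifications with the generic fibers of these
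families are defined. Choose an alteration $T'\to T$ with function field $K'$ which
maps to a projective compactification over $T$ of each $\spec(A_i)$. Every point of
$T'$ is the center of a valuation of $K$, so the preimages of the $\spec(A_i)$ cover
$T'$. The families on these open subsets glue by Theorem~\ref{thm:HS}(4).
\end{proof}

\begin{proposition}\label{prop:param}
There are a projective $S$-scheme $Z$, which is a finite disjoint union of normal
integral schemes, and a family $F\in\sM_X(r,\chi)(Z)$ in which every geometric point
of $\sM_X(r,\chi)$ occurs.
\end{proposition}

\begin{proof}
Take $T$ and $A$ as provided by Proposition~\ref{prop:bounded}. Stratify $T$ by
integral quasi-projective $S$-schemes over which $A$ is ULA and on which the
perversity, the rank and the Euler characteristic of the fibers are constant. Keep
the strata on which $A$ belongs to $\sM_X(r,\chi)$. Apply Lemma~\ref{lem:extend} to
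a projective compactification of each. By Theorem~\ref{thm:HS}(4), the resulting
family agrees with $A$ over the preimage of the stratum.
\end{proof}

For any family $F$ over a projective $S$-scheme $Z$, we write $R\subset Z\times_SZ$
for the reduced closed subscheme of pairs $(z,z')$ with $F_z\simeq F_{z'}$. It
exists by Lemma~\ref{lem:closed}.

\begin{lemma}\label{lem:recognize}
Let $Z$ be projective over $S$, and suppose that every geometric point of
$\sM_X(r,\chi)$ occurs in $F\in\sM_X(r,\chi)(Z)$. Let $Z\to M$ be a surjection onto a
projective $S$-scheme whose geometric fibers are the $R$-classes. Then $M$ is a
coarse moduli space.
\end{lemma}

\begin{proof}
Valuation rings $\sO$ with algebraically closed fraction field $K$ form a
conservative family of points for the $h$-topology \cite{GL}. Each of $Z$, $M$ and
$\pi_0\sM_X(r,\chi)$ has the same stalk at $\sO$ as at $K$, by properness and by
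Theorem~\ref{thm:HS}(1) and (2). So after sheafification the maps $Z\to M$ and
$Z\to\pi_0\sM_X(r,\chi)$ are surjections with the same kernel pair.
\end{proof}

\section{Depth, height and the conductor bundle}

We now take $X=\PP^1$ and attach a $\QQ$-line bundle to a family of perverse
sheaves. In \S\ref{ss:negligible} we reduce numerical questions about sheaves to
questions about covers. In \S\ref{ss:depth} we express depth and height in terms of
nodal models. The line bundle is constructed in \S\ref{ss:bundle}, and its
positivity is proved in \S\ref{ss:positive}.

\subsection{Negligible classes}\label{ss:negligible}

For an algebraically closed field $K$, put
$\sK(K)=K_0(D^b_c(\PP^1_K,\Lambda))\otimes\QQ$. The invariants $V$ and $a_x$ extend
linearly to $\sK(K)$. We write $[x]$ for the class of the rank one skyscraper sheaf
at $x$. For any map $\pi\colon Y\to\PP^1_K$ from a smooth proper connected curve, we
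write $[Y]$ for the class of $R\pi_*\Lambda[1]$. If $Y$ has genus $g$ and $\pi$ is
constant with value $x$, then $[Y]=(2g-2)[x]$.

Let $V$ be a rational combination of representations of a finite group $G$ over
$\Lambda$. For $\sigma\in G$ of order prime to $\ell$, let $\tau_V(\sigma)\in\QQ$
be the average of the Brauer character of $V$ over the generators of
$\langle\sigma\rangle$. By induction on cyclic subgroups, $\tau_V=0$ if and only if
$\dim V^Q=0$ for all subgroups $Q$ of order prime to $\ell$. The vanishing of
$\tau_V$ is unaffected by inflation.

\begin{definition}
A class $\alpha\in\sK(K)$ is \emph{negligible} if $\tau_{V(\alpha)}=0$ and
$\chi(\alpha_x)=0$ for all $x\in\PP^1(K)$.
\end{definition}

This condition can be checked after an algebraically closed extension of $K$. It
implies $a_x(\alpha)=0$ for all $x$, because the Swan conductor only involves
invariants under $p$-groups.

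\begin{lemma}\label{lem:artin}
Let $F$ be a perverse sheaf such that $V(F)$ factors through the group $G$ of a
Galois cover $Y$. Suppose that $x_1,\dots,x_m$ include the singular points of $F$
and the branch points of $Y$. Then there are rational numbers $c_H$ and $c_i$ with
\begin{equation}\label{eq:artin}
[F]=\sum_{H\subset G}c_H[Y/H]+\sum_ic_i[x_i]+(\text{a negligible class}).
\end{equation}
\end{lemma}

\begin{proof}
Extend $\tau_{V(F)}$ by zero to $G$. This is a $\QQ$-valued class function whose
value at $\sigma$ depends only on $\langle\sigma\rangle$. By Artin's theorem
\cite[\S13.1]{SerRep} it is a rational combination of permutation characters, which
gives the $c_H$. The class $[F]-\sum c_H[Y/H]$ has stalks of Euler characteristic
zero away from the $x_i$, and we choose the $c_i$ to correct the remaining stalks.
\end{proof}

The proof of the next lemma follows the method of Deligne and Illusie \cite{Ill};
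compare also \cite{Vid}.

\begin{lemma}\label{lem:negligible}
Over a geometric trait $\sO$, the nearby cycles of a negligible class $\alpha$ are
negligible.
\end{lemma}

\begin{proof}
Let $V=V(\alpha)$ factor through the group $G$ of a Galois cover
$\pi\colon Y\to\PP^1$. Let $I\subset D\subset G$ be the inertia and decomposition
groups of an extension of the Gauss valuation. By Lemma~\ref{lem:generic},
$V(\Psi\alpha)$ is the virtual representation $V^I$ of $D/I$. A subgroup of $D/I$ of
order prime to $\ell$ has preimage of order prime to $\ell$. Hence
$\tau_{V(\Psi\alpha)}=0$.

Choose a dense open $j\colon U\to\PP^1$ over which $\pi$ is \'etale and $\alpha$ is
lisse. The stalks of $\alpha$ have Euler characteristic zero, so
$\alpha=j_!j^*\alpha$. Fix a closed point $x$ of the special fiber and put
$C=\Psi(j_!j^*\pi_*\ZZ_\ell)_x$. The sheaf $j_!j^*\pi_*\ZZ_\ell$ has free stalks over
$\ZZ_\ell[G]$. By the projection formula and the constructibility of nearby cycles,
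$C$ is a perfect complex of $\ZZ_\ell[G]$-modules, and $(\Psi\alpha)_x$ is the class
of $C\otimes^L_{\ZZ_\ell[G]}V[1]$. So $-\chi((\Psi\alpha)_x)$ is the inner product of
the character of $C$ with the Brauer character of $V$, taken over the elements of
order prime to $\ell$ \cite[\S18.1]{SerRep}.

It is now enough to show that the character of $C$ is integer-valued. Indeed, its
value at $\sigma$ then depends only on $\langle\sigma\rangle$, and we may replace the
Brauer character by $\tau_V=0$. Extend $\pi$ to a stable map $\sY\to\PP^1_\sO$. The
extension exists and is unique \cite{AO}, so $G$ acts on it. By proper base change,
the virtual representation $C\otimes\QQ_\ell$ is $R\Gamma(\pi^{-1}(x),\QQ_\ell)$
minus two terms. The first is the sum of the vanishing cycles at the nodes in
$\pi^{-1}(x)$. The second is the permutation representation on the points of
$Y\setminus\pi^{-1}(U)$ which specialize into $\pi^{-1}(x)$. Now $G$ permutes the
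vanishing cycles up to sign, and an automorphism of a proper scheme of dimension
$\leq1$ has integer trace on its cohomology.
\end{proof}

\subsection{Depth and height}\label{ss:depth}

\begin{definition}
Let $Z$ be a normal integral noetherian scheme. A \emph{degenerating cover} over $Z$
is a nodal family $\sY\to Z$ with a map $\pi\colon\sY\to\PP^1_Z$, such that the
geometric generic fiber $Y$ is a cover whose branch points are among distinct
sections $x_1,\dots,x_m\colon Z\to\PP^1$.
\end{definition}

The stack of stable maps is proper over $\ZZ$ with finite diagonal \cite{AO}. So if
$Z$ is excellent, any cover over its geometric generic point extends to a
degenerating cover over an alteration of $Z$. For any nodal family with a map to
$\PP^1$, we set $\kappa(\sY)=\langle\omega_{\sY/Z},\pi^*\sO(1)\rangle$.

Given a degenerating cover, let $\Omega\subset\PP^1_Z$ be the largest open subset
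over which $\pi$ is finite. Its complement has finite fibers over $Z$ and misses the
generic fiber, so it has codimension $\geq2$. Over $\Omega$ the map $\pi$ is flat, by
the fiberwise criterion, and thus it has a discriminant divisor $\Delta$. Let
$\Gamma_i$ be the graph of $x_i$. The conductor-discriminant formula on the generic
fiber gives
\begin{equation}\label{eq:Delta}
\Delta=\sum_ia_{x_i}([Y])\,\Gamma_i+\mathrm{pr}^*\Theta(\sY)
\end{equation}
for an effective divisor $\Theta(\sY)$ on $Z$. This divisor is Cartier, since
$\Omega\setminus\bigcup\Gamma_i\to Z$ is faithfully flat. Its support is the set of
points where $\pi$ is inseparable on a noncontracted component of the fiber. In
particular it contains no point of characteristic zero.

\begin{lemma}\label{lem:kappa}
We have $\kappa(\sY)=\Theta(\sY)+\sum_ia_{x_i}([Y])\,x_i^*\sO(1)$ in
$\mathrm{Pic}(Z)$.
\end{lemma}

\begin{proof}
Consider the nodal family $\sY\times\PP^1\to Z\times\PP^1$. The graph of $\pi$ is a
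divisor in the class $\pi^*\sO(1)\boxtimes\sO(1)$, and it is finite flat over
$\Omega$. Pairing it with $\omega_{\sY/Z}$, we find
$\mathrm{Nm}_\pi(\omega_{\sY/Z})\simeq\kappa(\sY)\boxtimes\sO(2g-2)$ on $\Omega$,
where $g$ is the genus. The discriminant is the norm of the different, which is a
section of $\omega_{\sY/Z}\otimes\pi^*\sO(2)$. Therefore
$\sO(\Delta)\simeq\kappa(\sY)\boxtimes\sO(2g-2+2\deg\pi)$ on $\Omega$, and by
normality on all of $\PP^1_Z$. Now use \eqref{eq:Delta} and
$\sO(\Gamma_i)\simeq x_i^*\sO(1)\boxtimes\sO(1)$.
\end{proof}

\begin{cons}[Depth]\label{cons:depth}
Let $\sO$ be a complete discrete valuation ring with perfect residue field of
characteristic $p$. Extend its valuation $v$ to an algebraic closure $K$ of its
fraction field, and let $\alpha\in\sK(K)$. Choose a Galois cover $Y$ whose group $G$
acts on $V=V(\alpha)$. Enlarge $\sO$ so that $Y$ and the action of $G$ are defined
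over its fraction field, and so that each $Y/H$ extends to a degenerating cover
$\sY_H$ over $\sO$. Let $w$ extend the Gauss valuation to the function field of $Y$
over $\mathrm{Frac}(\sO)$, with valuation ring $\sO_w$. For $s>0$, let $I_s$ be the
group of those $\sigma$ in the decomposition group of $w$ with $w(\sigma y-y)\geq s$
for all $y\in\sO_w$. We set
\begin{equation}\label{eq:depth}
\dep(\alpha)=\int_0^\infty|I_s|\,\codim V^{I_s}\,ds .
\end{equation}
\end{cons}

\begin{lemma}\label{lem:depth}
The groups $I_s$ are $p$-groups, and $\dep([Y/H])=v(\Theta(\sY_H))$. The number
$\dep(\alpha)$ is independent of the choices. It is linear in $\alpha$, it vanishes
on skyscraper sheaves and negligible classes, and it is nonnegative on perverse
sheaves.
\end{lemma}

\begin{proof}
The schemes $\sY_H$ are normal with reduced special fibers. So $\sO_w$ is a local
ring of $\sY_{\{1\}}$ and has ramification index $1$ over the Gauss valuation ring.
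The order of the inertia group is then the inseparable degree of the residue
extension, a power of $p$. Moreover $v(\Theta(\sY_H))$ is the valuation of the
discriminant of the integral closure of the Gauss valuation ring in the function
field of $Y/H$.

The residue extension is a finite extension of function fields in one variable over
a perfect field, so it is simple. Hence the completion of $\sO_w$ is generated by one
element $y$ over the completed Gauss valuation ring. Put $i(\sigma)=w(\sigma y-y)$ for
$\sigma\neq1$ in the decomposition group, and $i(\sigma)=0$ outside that group. Then
$I_s=\{1\}\cup\{\sigma:i(\sigma)\geq s\}$, and the different of $Y\to Y/H$ at $w$ has
valuation $\sum_{\sigma\in H\setminus\{1\}}i(\sigma)$. Summing over the conjugates of
$w$, the norm of this different to $\PP^1$ has valuation
$\sum_{g\in G}\sum_{\sigma\in H\setminus\{1\}}i(g^{-1}\sigma g)$. By transitivity of
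the different,
\[ v(\Theta(\sY_H))=\frac1{|H|}\sum_{g\in G}\sum_{\sigma\notin H}i(g^{-1}\sigma g)
=\sum_{\sigma\neq1}i(\sigma)\cdot\#\{\text{points of $G/H$ moved by $\sigma$}\}. \]
By the orbit-counting formula, this is \eqref{eq:depth} for $V=\Lambda[G/H]$.

Since the $I_s$ are $p$-groups, \eqref{eq:depth} is linear in $\alpha$ and vanishes
on negligible classes. It clearly vanishes on skyscraper sheaves and is nonnegative
on perverse sheaves. The number $v(\Theta(\sY_H))$ depends only on the function field
of $Y/H$, and it does not change when $\sO$ is enlarged, because discriminants
commute with base change. Any two Galois covers are dominated by a third, so
Lemma~\ref{lem:artin} gives the independence of the choices.
\end{proof}

\begin{definition}[Height]
Let $B$ be a smooth projective connected curve over $\Fpbar$, let $K$ be an algebraic
closure of its function field, and let $\alpha\in\sK(K)$. Choose a Galois cover $Y$ as
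above. Choose a finite map $B'\to B$ of such curves so that $Y$, the action of $G$ and
the points $x$ with $a_x(\alpha)\neq0$ are defined over the function field of $B'$.
We set
\[ h(\alpha)=\frac1{[B':B]}\Bigl(\sum_xa_x(\alpha)\deg(x\colon B'\to\PP^1)
+\sum_{b\in B'}\dep_b(\alpha)\Bigr), \]
where $\dep_b$ is the depth for the normalized valuation at $b$.
\end{definition}

The sum is finite and independent of $B'$. The function $h$ is linear, vanishes on
negligible classes, and is nonnegative on perverse sheaves. For a degenerating cover
$\sY$ over $B$ with generic fiber $Y$, Lemmas~\ref{lem:kappa} and~\ref{lem:depth} give
\begin{equation}\label{eq:hkappa}
h([Y])=\deg\kappa(\sY).
\end{equation}
If $F$ is perverse and the group $G$ of $Y$ acts faithfully on $V(F)$, then
\eqref{eq:faithful} and the same termwise comparison in \eqref{eq:depth} give
\begin{equation}\label{eq:hfaithful}
h([Y])\leq|G|\,h(F).
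\end{equation}

Formula \eqref{eq:hkappa} remains true without separability. This is the numerical
identity on which the paper rests.

\begin{lemma}\label{lem:frobenius}
Let $\sY\to B$ be a nodal family whose geometric generic fiber $Y$ is smooth and
connected, and let $\pi\colon\sY\to\PP^1_B$ be any $B$-morphism. Then
$h([Y])=\deg\kappa(\sY)$.
\end{lemma}

\begin{proof}
If $\pi$ is constant on $Y$, then it factors through a section $x$, and both sides
equal $(2g-2)\deg(x)$. Otherwise, on the generic fiber $\pi=\pi'\circ\mathrm{Fr}$,
where $\mathrm{Fr}\colon\sY\to\sY'$ is an iterated relative Frobenius over $B$, of
degree $p^n$ say, and $\pi'$ is separable. The nodal family $\sY'$ is normal and
$\mathrm{Fr}$ is finite and surjective, so $\pi'$ is a morphism on all of $\sY'$. We
have $[Y]=[Y']$ by topological invariance of the \'etale site. We also have
$\mathrm{Fr}^*\omega_{\sY'/B}=\omega_{\sY/B}^{\otimes p^n}$, whence
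\[ \deg\kappa(\sY)=p^{-n}\,\mathrm{Fr}^*\omega_{\sY'/B}\cdot\mathrm{Fr}^*\pi'^*\sO(1)
=\deg\kappa(\sY'). \]
After a finite extension of $B$, formula \eqref{eq:hkappa} applies to $\sY'$.
\end{proof}

\subsection{The conductor bundle}\label{ss:bundle}

\begin{cons}\label{cons:L}
Let $Z$ be a normal integral scheme of finite type over $\ZZ[1/\ell]$, with geometric
generic point $\eta$, and let $F$ be a family of perverse sheaves over $Z$. Let $Y$ be
the Galois cover defined by $V(F_\eta)$, with group $G$. We call $F$ \emph{prepared} if
the singular points of $F_\eta$ extend to sections $x_1,\dots,x_m\colon Z\to\PP^1$ and
each $Y/H$ extends to a degenerating cover $\sY_H$ over $Z$. Every family becomes
prepared on an alteration.

Suppose that $F$ is prepared, and choose an expression \eqref{eq:artin} for $F_\eta$.
Put $a_i=a_{x_i}(F_\eta)$, $N=\sum a_i$, and
\[ \beta=\sum_ia_ix_i\colon Z\to\mathrm{Sym}^N\PP^1=\PP^N,\qquad
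\Theta=\sum_Hc_H\Theta(\sY_H),\qquad L=\beta^*\sO(1)+\Theta . \]
We call the $\QQ$-line bundle $L$ the \emph{conductor bundle}. Since
$\beta^*\sO(1)=\sum a_ix_i^*\sO(1)$ and $a_i=\sum_Hc_Ha_{x_i}([Y/H])+c_i$,
Lemma~\ref{lem:kappa} shows that
\begin{equation}\label{eq:L}
L=\sum_Hc_H\,\kappa(\sY_H)+\sum_ic_i\,x_i^*\sO(1).
\end{equation}
\end{cons}

The construction uses only the generic fiber of $F$. The next theorem says that it
computes the invariants of every fiber, including those where the rank drops.

\begin{theorem}[Conservation of conductors]\label{thm:conservation}
Let $F$ be a prepared family over $Z$.
\begin{enumerate}
\item For every map $B\to Z$ from a smooth projective connected curve over $\Fpbar$,
we have $\deg(L|_B)=h(F|_B)$.
\item Let $\sO$ be the ring of integers in a finite extension of $\QQ_p$, and let
$z\in Z(\sO)$. Then $v(z^*\Theta)$ is the depth of the geometric generic fiber of
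$z^*F$.
\item For every geometric point $z$ of characteristic zero, $\beta(z)=\dv(F_z)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $z$ be a geometric point of $Z$, and let $\sY$ be one of the $\sY_H$. Let $Y_j$ be
the normalized components of $\sY_z$, and put
\[ \Psi_z(\sY)=\sum_j[Y_j]+2\sum_{n}[\pi(n)], \]
where $n$ runs over the nodes of $\sY_z$. Specialize from the generic point of $Z$ to
$z$ along a geometric trait. In the Grothendieck group of $\sY_z$, the nearby cycles of
$\Lambda$ are the constant sheaf minus one skyscraper at each node. The constant sheaf
is in turn the direct image of $\Lambda$ from the normalization, minus one skyscraper
at each node. By proper base change, $\Psi_z(\sY_H)$ is thus the class of the nearby
cycles of $[Y/H]$. Since $F$ is ULA, Lemma~\ref{lem:negligible} gives
\begin{equation}\label{eq:special}
[F_z]=\sum_Hc_H\Psi_z(\sY_H)+\sum_ic_i[x_i(z)]+(\text{a negligible class}).
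\end{equation}

For (1), take $z$ to be the geometric generic point of $B$. By \eqref{eq:L} and
\eqref{eq:special}, we must show that $\deg\kappa(\sY_B)=h(\Psi_z(\sY))$. After a
finite extension of $B$, we may assume that the components, the nodes and the branches
at the nodes of the generic fiber of $\sY_B$ are rational. The nodes then extend to
disjoint sections. Normalizing along them gives a disjoint union of nodal families
$\sY_j$ with generic fibers $Y_j$. The pullback of $\omega_{\sY_B/B}$ to $\sY_j$ is
$\omega_{\sY_j/B}$ twisted by the sections lying over the nodes, and there are two such
sections for each node. Hence
\[ \deg\kappa(\sY_B)=\sum_j\deg\kappa(\sY_j)+2\sum_n\deg\pi(n). \]
This equals $h(\Psi_z(\sY))$ by Lemma~\ref{lem:frobenius}.

For (2), enlarge $\sO$ and decompose $z^*\sY$ into families $\sY_j$ in the same way.
The map $\bigsqcup\sY_j\to z^*\sY$ is an isomorphism over the local ring of
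$\PP^1_\sO$ at the generic point of the special fiber, and the $\sY_j$ with $Y_j$
contracted do not meet that local ring. The other $Y_j$ are covers, since the generic
characteristic is zero. By Lemma~\ref{lem:depth},
$v(z^*\Theta(\sY))=\sum_j\dep([Y_j])=\dep(\Psi_z(\sY))$. Now apply \eqref{eq:special}.

For (3), we must see that $\dv$ commutes with $\Psi$ over a geometric trait of residue
characteristic zero. This is clear for skyscraper sheaves. It remains to treat
$j_!E[1]$, where $E$ is a local system of rank $e$ on the complement of a finite set
$\Sigma$. By Lemma~\ref{lem:generic} and purity, $E$ extends to the complement of the
closure of $\Sigma$. If $n\geq1$ points of $\Sigma$ specialize to $x$, then Deligne's
formula \cite[Th.~5.1.1]{Lau} gives $\chi(\Psi(j_!E[1])_x)=(n-1)e$. The total dimension
at $x$ is thus $ne$, as required.
\end{proof}

\subsection{Positivity}\label{ss:positive}

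As $h\geq0$ on perverse sheaves, the conductor bundle is nef on the fibers of positive
characteristic. We next show that it is big wherever the family varies maximally.

\begin{proposition}\label{prop:big}
Let $T$ be a projective variety over $\Fpbar$ and $F$ a family of perverse sheaves over
$T$. Let $L$ be a $\QQ$-line bundle on $T$ with $\deg(L|_B)=h(F|_B)$ for all smooth
projective curves $B\to T$. Suppose that there is a dense open $T^\circ\subset T$ on
which each isomorphism class occurs only finitely often. Then $L$ is big.
\end{proposition}

\begin{proof}
We may alter $T$ and shrink $T^\circ$. So we may assume that there are a degenerating
cover $f\colon\sY\to T$, of genus $g$ and degree $d$, and sections $x_1,\dots,x_m$ of
$\PP^1$, with the following property. For every geometric point $t$ of $T^\circ$, the
fiber $\sY_t$ is the Galois cover defined by $V(F_t)$, and the $x_i(t)$ are the
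distinct singular points of $F_t$. Choose $e$ with $ed>2g$, an integer $n>(ed)^2+2d$,
and distinct $u_1,\dots,u_n\in\Fpbar$. After another alteration, there are sections
$y_1,\dots,y_n$ of $f$ with $\pi(y_j)=u_j$.

Evaluation at the $y_j$ is a map $f_*\pi^*\sO(e)\to\sO_T^n$. Over $T^\circ$ it is the
inclusion of a subbundle, with fibers $W_t=H^0(\sY_t,\pi^*\sO(e))$. Together with the
$x_i$, it defines a morphism $\gamma\colon T^\circ\to\mathrm{Gr}\times(\PP^1)^m$, where
$\mathrm{Gr}$ is a Grassmannian.

We claim that $\gamma$ has finite fibers. The linear system $W_t$ embeds $\sY_t$ as a
curve of degree $ed$, and $\gamma(t)$ determines the images of the $y_j(t)$. Two
distinct integral curves of degree $ed$ have at most $(ed)^2$ common points, so
$\gamma(t)$ determines the pointed curve $\sY_t$. Two distinct maps of degree $d$ to
$\PP^1$ agree at no more than $2d$ points, so $\gamma(t)$ also determines $\pi$. It
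therefore determines the singular set of $F_t$, and leaves finitely many possibilities
for $V(F_t)$. Since $\chi(F_t)$ is constant, the triangle used in
Proposition~\ref{prop:bounded} leaves finitely many possibilities for $F_t$. This proves
the claim. Altering $T$ once more, we may assume that $\gamma$ is defined on $T$. Then
$A=\gamma^*(\sO(1)\boxtimes\sO(1,\dots,1))$ is big.

Let $B\to T$ be a smooth projective curve meeting $T^\circ$, and put
$W=f_{B*}\pi^*\sO(e)$. The sheaf $R^1f_{B*}\pi^*\sO(e)$ is torsion, and $\pi^*\sO(1)$
has self-intersection zero. By Riemann--Roch,
\[ \deg W\geq\deg Rf_{B*}\pi^*\sO(e)
=\deg f_{B*}\omega_{\sY_B/B}-\tfrac e2\deg\kappa(\sY_B). \]
The first term on the right is the degree of the Hodge bundle of a semi-abelian scheme,
so it is nonnegative \cite[Ch.~V, \S2]{FC}. The degree of $B\to\mathrm{Gr}$ is minus the
degree of the saturation of $W$ in $\sO_B^n$, which is at most $-\deg W$. By
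\eqref{eq:hkappa} and \eqref{eq:hfaithful}, it is at most $\frac{ed}2h(F|_B)$. Also
$\sum_i\deg(x_i|_B)\leq h(F|_B)$. With $c=\frac{ed}2+1$, we obtain
\begin{equation}\label{eq:bound}
A\cdot B\leq c\,L\cdot B .
\end{equation}

Let $k=\dim T$, which we may assume positive. Write $A$ as the sum of an ample
$\QQ$-divisor $A'$ and an effective one. For rational $\varepsilon>0$, the class
$L+\varepsilon A'$ is ample. Applying \eqref{eq:bound} to general complete intersection
curves gives
\[ A'\cdot(L+\varepsilon A')^{k-1}\leq c\,L\cdot(L+\varepsilon A')^{k-1}. \]
Let $\nu$ be maximal with $L^\nu\cdot A'^{k-\nu}>0$. If $\nu<k$, then as
$\varepsilon\to0$ the left side is at least a positive multiple of
$\varepsilon^{k-1-\nu}$, while the right side is $O(\varepsilon^{k-\nu})$. This is
impossible. So $L^k>0$, and the nef class $L$ is big.
\end{proof}

\section{Quotients by proper equivalence relations}

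This section contains two general results on quotients, and does not involve \'etale
sheaves. In \S\ref{ss:lin} we construct a quotient from a semiample line bundle with a
descent datum. In \S\ref{ss:keel} we give a numerical criterion for semiampleness over
$\Fpbar$.

We first recall the theorems we need. A \emph{geometric quotient} by a finite
set-theoretic equivalence relation is a categorical quotient which is a finite morphism
and whose geometric fibers are the equivalence classes.

\begin{theorem}\label{thm:cited}
\begin{enumerate}
\item \textup{(Keel \cite[Theorem 0.2, Lemmas 1.4 and 2.16]{Keel})} A nef line bundle $L$
on a projective scheme over a field of characteristic $p$ is semiample if its
restriction to $\mathbb{E}(L)$ is. Here $\mathbb{E}(L)$ is the reduced closure of the
union of the subvarieties on which $L$ is not big. Semiampleness can be tested on the
reduced scheme. Over $\Fpbar$, numerically trivial line bundles are torsion.
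\item \textup{(Koll\'ar \cite[Theorem 6, Lemma 17]{Kol})} A finite set-theoretic
equivalence relation on a scheme $C$ has a geometric quotient if $C$ is of finite type
over a field of characteristic $p$. The same holds if $C$ is finite over a noetherian
base and the relation is over that base.
\item \textup{(Witaszek \cite[Theorem 1.4]{Wi1})} If $C$ is separated and of finite type
over an excellent base, a geometric quotient exists provided that it exists for $C_\QQ$.
\item \textup{(Witaszek \cite{Wi2})} A line bundle on a proper $\ZZ[1/\ell]$-scheme is
semiample if it is semiample on the generic fiber and on every closed fiber.
\end{enumerate}
\end{theorem}

In (2) and (3), quotients are taken among separated algebraic spaces.

\subsection{Linearized line bundles}\label{ss:lin}

Let $\mathfrak o$ be $\Fpbar$ or $\ZZ[1/\ell]$. Let $Z$ be a reduced projective
$\mathfrak o$-scheme, and let $R\subset Z\times_{\mathfrak o}Z$ be a reduced closed
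subscheme which is an equivalence relation on geometric points.

\begin{definition}
A \emph{linearization} of a line bundle $L$ on $Z$ is an isomorphism
$\varphi\colon p_1^*L\to p_2^*L$ on $R$ which satisfies the cocycle condition at
geometric points. A section $s$ of $L^{\otimes m}$ is \emph{invariant} if
$\varphi(p_1^*s)=p_2^*s$.
\end{definition}

\begin{lemma}\label{lem:quotient}
Let $L$ be a semiample linearized line bundle. Assume the following.
\begin{enumerate}[label=\textup{(\alph*)}]
\item In the geometric fibers over closed points of $\spec(\mathfrak o)$, every integral
curve of $L$-degree zero lies in a single class.
\item A power of $L|_{Z_\QQ}$ is generated by invariant sections.
\end{enumerate}
Then there is a surjection from $Z$ onto a projective $\mathfrak o$-scheme $M$ whose
geometric fibers are the classes. A power of $L$ is generated by invariant sections and
is the pullback of an ample line bundle on $M$.
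\end{lemma}

\begin{proof}
Let $\widetilde Z=\spec_Z\bigoplus_{m\geq0}L^{\otimes m}$ and
$C=\spec\bigoplus_{m\geq0}H^0(Z,L^{\otimes m})$. As $L$ is semiample, $C$ is of finite
type, and $c\colon\widetilde Z\to C$ is proper with geometrically connected fibers. The
linearization defines a closed equivalence relation $\widetilde R$ on $\widetilde Z$. We
enlarge it by declaring equivalent any two points of the zero section over the same
geometric point of the base. It is proper over $\widetilde Z$.

We claim that each fiber of $c$ lies in one class. By the density of closed points, it
is enough to consider the reduced geometric fiber $P$ over a closed point of $C$. Either
$P$ lies in the zero section, and there is nothing to prove, or it is disjoint from the
zero section. In the latter case $L$ is trivial on $P$. By (a) and connectedness, the
image of $P$ in $Z$ lies in one class. Comparing two points of $P$ by means of $\varphi$
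gives a regular function on $P\times P$. It equals $1$ on the diagonal, hence everywhere.
This proves the claim.

So $\widetilde R$ is the preimage of a closed equivalence relation on $C$. That relation
is proper and affine over $C$, hence finite. The sections in (b) give a finite map from
$C_\QQ$ to an affine space which is constant on classes. By Theorem~\ref{thm:cited}(2)
and (3), the geometric quotient of $C$ exists. It is affine by Chevalley's theorem, so
it is the spectrum of the ring $\sA$ of invariant functions. This ring is graded, and
$\sA_m$ is the module of invariant sections for $m>0$.

The map $C\to\spec(\sA)$ is finite. Hence $\sA$ is finitely generated, and the invariant
sections of positive degree have no common zero on $Z$. Put $M=\mathrm{Proj}(\sA)$. The
fibers of $\widetilde Z\to\spec(\sA)$ are the $\widetilde R$-classes. Passing to
$\mathbb{G}_m$-orbits, we see that the fibers of $Z\to M$ are the $R$-classes.
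\end{proof}

\subsection{A numerical criterion}\label{ss:keel}

\begin{proposition}\label{prop:keel}
Let $\mathfrak o=\Fpbar$, and let $L$ be a nef line bundle on $Z$. Assume the following.
\begin{enumerate}
\item The bundles $p_1^*L$ and $p_2^*L$ are numerically equivalent on $R$.
\item If $T\subset Z$ is a closed subvariety with a dense open subset which meets every
class in a finite set, then $L|_T$ is big.
\end{enumerate}
Then $L$ is semiample and satisfies condition \textup{(a)} of Lemma~\ref{lem:quotient}.
\end{proposition}

\begin{proof}
Let $T\subset Z$ be a closed subvariety. The map $R\cap(T\times T)\to T$ is proper. By
semicontinuity, either $T$ is as in (2), or every class which meets $T$ does so in
positive dimension. For a curve $T$ this gives (a).

By (1) and Theorem~\ref{thm:cited}(1), there is an isomorphism $p_1^*L\simeq p_2^*L$
after replacing $L$ by a power. Its failure to be a cocycle is a unit on the proper
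scheme $(R\times_ZR)_{\mathrm{red}}$, and such a unit has finite order. So we may assume
that $L$ is linearized.

The hypotheses pass to reduced closed subschemes. By noetherian induction, we may assume
that $L$ is semiample on every reduced closed $Z'\subsetneq Z$.

Suppose first that some such $Z'$ meets every class. By Lemma~\ref{lem:quotient}, a power
of $L|_{Z'}$ is generated by invariant sections. Let $s$ be one of them, and consider the
proper surjection $p_1\colon R'=R\cap(Z\times Z')\to Z$. The two pullbacks of the section
$\varphi^{-1}(p_2^*s)$ to $R'\times_ZR'$ agree at all geometric points. By descent for
line bundles on perfect schemes (\cite[Theorem 4.1]{BS}, or \cite[Theorem 5.16]{BM}),
this section descends to the perfection of $Z$. A $p$-power of it is then a section on
$Z$, and it is nonzero at every point equivalent to a point where $s$ is nonzero. Hence
$L$ is semiample.

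Suppose now that no such $Z'$ exists. Then every irreducible component $T$ of $Z$ is as
in (2). Indeed, otherwise a hyperplane section of $T$ would meet every class meeting $T$,
and its union with the other components would be such a $Z'$. So $L$ is big on every
component, and $\mathbb{E}(L)\neq Z$ by Kodaira's lemma. Thus $L$ is semiample on
$\mathbb{E}(L)$, and we conclude by Keel's theorem.
\end{proof}

\section{The main result}

We now combine the three preceding sections. What is left is to glue the quotients in
the various characteristics, and for this we use parts (2) and (3) of
Theorem~\ref{thm:conservation}.

\begin{proposition}\label{prop:main}
Let $Z$ be a finite disjoint union of normal integral projective $\ZZ[1/\ell]$-schemes.
Let $F$ be a family of perverse sheaves on $\PP^1_Z$ which is prepared on each component,
with conductor bundle $L$. Then there is a surjection from $Z$ onto a projective
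$\ZZ[1/\ell]$-scheme $M$ whose geometric fibers are the $R$-classes. Moreover $L$ is the
pullback of an ample $\QQ$-line bundle $\sL$ on $M$.
\end{proposition}

\begin{proof}
Choose $m$ so that $m\Theta$ is a Cartier divisor, and put
$L_m=\beta^*\sO(m)\otimes\sO(m\Theta)$. We replace $m$ by a multiple whenever necessary.
We check the hypotheses of Lemma~\ref{lem:quotient} for $L_m$.

\emph{Semiampleness.} Fix $p\neq\ell$. By Theorem~\ref{thm:conservation}(1), $L_m$ is nef
on $Z_{\Fpbar}$. Its two pullbacks to $R_{\Fpbar}$ have the same degree on every curve,
since the height depends only on the isomorphism class of the geometric generic fiber.
Proposition~\ref{prop:big} gives the remaining hypothesis of
Proposition~\ref{prop:keel}. Hence $L_m$ is semiample on $Z_{\mathbb{F}_p}$ and satisfies
(a). On $Z_\QQ$ we have $L_m=\beta^*\sO(m)$. So $L_m$ is semiample by
Theorem~\ref{thm:cited}(4).

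\emph{The linearization in characteristic zero.} By Theorem~\ref{thm:conservation}(3),
$\beta\circ p_1=\beta\circ p_2$ on $R_\QQ$. This gives a linearization $\varphi_\QQ$ of
$L_m|_{Z_\QQ}$. The sections pulled back along $\beta$ are invariant, so (b) holds.

\emph{Extension of the linearization.} The bundle $N=p_2^*L_m\otimes p_1^*L_m^{-1}$ is
trivial on $R_\QQ$ and torsion on each closed fiber of $R$. By
Theorem~\ref{thm:cited}(4) it is semiample. It has degree zero on all curves in fibers,
so a power of it is pulled back from $D=\Gamma(R,\sO_R)$. The ring $D$ is reduced and
finite over $\ZZ[1/\ell]$. It is therefore the product of some finite fields and of an
order $D_0$ in a product of number fields. Its Picard group is finite, so we may assume
that $N$ is trivial. Then $\varphi_\QQ$ is given by an element
$u\in(D_0\otimes\QQ)^\times$.

Let $\sO$ be the ring of integers in a finite extension of $\QQ_p$, and let
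$(z,z')\in R(\sO)$. Then $\beta(z)=\beta(z')$ as $\sO$-points. Hence the valuation of $u$
at $(z,z')$ is $m\,(v(z'^*\Theta)-v(z^*\Theta))$. This vanishes by
Theorem~\ref{thm:conservation}(2), because the two sheaves have isomorphic geometric
generic fibers. Every connected component of $R_\QQ$ has a closed point and $R$ is proper,
so every finite place of $D_0\otimes\QQ$ not dividing $\ell$ arises from such a point
$(z,z')$. Thus $u$ is a unit in the normalization of $D_0$, and a power of $u$ lies in
$D_0^\times$.

We may therefore assume that $\varphi_\QQ$ extends to an isomorphism $\varphi$ on $R$. The
failure of $\varphi$ to be a cocycle is a unit on $(R\times_ZR)_{\mathrm{red}}$ which
equals $1$ in characteristic zero. The global functions on this scheme form a ring of the
same shape as $D$, so the unit has finite order. A power of $\varphi$ is thus a
linearization, and Lemma~\ref{lem:quotient} applies.
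\end{proof}

\begin{theorem}[Projectivity of the moduli space]\label{thm:main}
Let $S$ be separated and of finite type over $\ZZ[1/\ell]$, and let
$q\colon X\to\PP^1_S$ be finite. Then $\sM_X(r,\chi)$ has a coarse moduli space which is
projective over $S$. For $X=\PP^1_{\ZZ[1/\ell]}$, it can be chosen to carry an ample
$\QQ$-line bundle $\sL$ with the properties stated in Theorem~\ref{thm:introL}.
\end{theorem}

\begin{proof}
First let $X=\PP^1_{\ZZ[1/\ell]}$. Take $Z$ and $F$ as in Proposition~\ref{prop:param},
and alter $Z$ so that $F$ is prepared. Proposition~\ref{prop:main} gives $M$ and $\sL$, and
$M$ is a coarse moduli space by Lemma~\ref{lem:recognize}. After a finite extension of $B$,
any family over a curve $B$ has the same generic fiber as the pullback of $F$ along a map
$B\to Z$. So the degree of $\sL$ on it is given by Theorem~\ref{thm:conservation}(1). Over
$\QQ$, the map $\beta$ is defined by invariant sections, so it factors through $M_\QQ$, and
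$\sL$ is the pullback of $\sO(1)$. The induced map is $\dv$ by
Theorem~\ref{thm:conservation}(3), and it is finite because $\sL$ is ample.

For general $X$, take $Z'$ and $F'$ as in Proposition~\ref{prop:param}. By
Lemma~\ref{lem:closed}, the pairs $(z',z)$ with $q_*F'_{z'}\simeq F_z$ form a closed subset
of $Z'\times Z$. Its reduced image in $Z'\times M$ maps to $Z'$ bijectively on geometric
points. Replacing $Z'$ by this image, we obtain a projective morphism $Z'\to M_S$ which
sends $z'$ to the class of $q_*F'_{z'}$. Let $Z'\to N\to M_S$ be its Stein factorization.

By Proposition~\ref{prop:bounded}, each geometric fiber of $Z'\to M_S$ is a finite union of
isomorphism classes. These are closed and disjoint, so each fiber of $Z'\to N$ lies in one
of them. The isomorphism relation therefore descends to a finite equivalence relation on
$N$ over $M_S$. By Theorem~\ref{thm:cited}(2) it has a geometric quotient, which is finite
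over $M_S$ and hence projective over $S$. It is a coarse moduli space by
Lemma~\ref{lem:recognize}.
\end{proof}

\section{Examples}

We illustrate the theorem with Artin--Schreier sheaves, and then use the same sheaves to
show that it fails for surfaces. We work over $\Fpbar$ and fix a nontrivial character
$\psi\colon\mathbb{F}_p\to\Lambda^\times$.

\begin{example}[A quadric cone]\label{ex:cone}
For $c\neq0$, let $F_{a,c}$ be the extension by zero of $\sL_\psi(c/(x-a))[1]$. It has rank
$1$ and Euler characteristic $0$, and its divisor is the point $a$ with multiplicity $2$.
Suppose that $a$ is integral and $v(c)<0$ for some valuation $v$. In the cover
$y^p-y=c/(x-a)$, substitute $y=c^{1/p}y'$. Then $y'$ generates an inseparable residue
extension, and a generator of the Galois group translates $y'$ by $c^{-1/p}$. So
$I_s=\ZZ/p$ for $s\leq-v(c)/p$, and $\dep(F_{a,c})=-v(c)$. By Lemma~\ref{lem:generic} the
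limit has rank $0$. It is perverse of Euler characteristic $0$, so it is zero.

The pairs $(a,c)$ are the nonzero tangent vectors of $\PP^1$. Compactify the tangent bundle
by the section $E$ on which $c=\infty$, and let $f$ be the class of a fiber. Then $E^2=-2$,
and the computation above gives $L=2f+E$. Thus $L\cdot E=0$, in accordance with
Theorem~\ref{thm:conservation}. Up to universal homeomorphism, the closure of this family
in $M_{\PP^1}(1,0)$ is the quadric cone obtained by contracting $E$. Its vertex is the zero
sheaf.

The automorphism group $\Lambda^\times$ of $F_{a,c}$ specializes to the trivial group at
the vertex. This cannot happen in a Deligne--Mumford stack, whose inertia is unramified.
\end{example}

\begin{example}[Failure for surfaces]\label{ex:surface}
By Lemma~\ref{lem:extend}, the sheaves $F_{0,c}$ extend to a family $F$ over a projective
curve $B$. It vanishes at a point $b_\infty$ over $c=\infty$. Consider the family of
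perverse sheaves $\Lambda_a\boxtimes F_b$ on $\PP^1\times\PP^1$, parametrized by
$(a,b)\in\PP^1\times B$, where $\Lambda_a$ is the skyscraper sheaf at $a$. It is ULA, being
the direct image of a pullback of $F$ under a closed immersion.

The family is constant on $\PP^1\times\{b_\infty\}$, and its fibers are pairwise
nonisomorphic on $\PP^1\times\{b\}$ for general $b$. By the rigidity lemma, no morphism from
the perfection of $\PP^1\times B$ to a scheme contracts the first curve without contracting
the others. So no substack of perverse sheaves on $\PP^1\times\PP^1$ which contains this
family has a coarse moduli space.
\end{example}

\section{An application: wild Hurwitz spaces}

Finally, we prove the two consequences announced in the introduction.

\begin{theorem}[The branch class over $\ZZ$]\label{thm:hurwitz}
Let $Z$ be a normal integral projective scheme over $\ZZ$, and let
$\pi\colon\sY\to\PP^1_Z$ be a family of stable maps whose geometric generic fiber $Y$ is a
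cover. Then $\kappa(\sY)=\langle\omega_{\sY/Z},\pi^*\sO(1)\rangle$ is semiample.
\end{theorem}

\begin{proof}
The assertion is local on $\spec(\ZZ)$, so we may invert a prime $\ell$. Semiampleness on a
normal scheme can be checked on an alteration, by Stein factorization and norms. By
Lemma~\ref{lem:extend}, we may thus assume that the perverse sheaf
$\pi_*\mathbb{F}_\ell[1]$ on the geometric generic fiber extends to a prepared family. The
cover $Y$ is a quotient of its Galois closure. So in Construction~\ref{cons:L} we may take
for \eqref{eq:artin} the expression with the single term $[Y]$, and $\sY$ as its model. Then
$L=\kappa(\sY)$ by \eqref{eq:L}, and $L$ is semiample by Proposition~\ref{prop:main}.
\end{proof}

The proof also identifies the resulting contraction. A curve of stable maps in
characteristic $p$ is contracted if and only if the nearby cycles of
$\pi_*\mathbb{F}_\ell[1]$ are constant along it. In particular, the latter condition does
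not depend on $\ell\neq p$.

\begin{theorem}[Loci of bounded depth are affinoid]\label{thm:affinoid}
Let $M=M_{\PP^1}(r,\chi)$, and let $U\subset M_\QQ$ be the affine open subset of perverse
sheaves which are not singular at $\infty$. There are an integer $m>0$ and functions
$f_1,\dots,f_n\in\Gamma(U,\sO_U)$ with the following property. For every $p\neq\ell$ and
every $F\in U(\overline{\QQ}_p)$ whose singular points lie in the closed unit disc,
\[ \dep(F)=-\frac1m\min_iv(f_i(F)). \]
For $s\in\QQ_{\geq0}$, those $F$ which in addition have depth $\leq s$ form an affinoid
domain.
\end{theorem}

\begin{proof}
Let $t$ be the section of $\sO(1)$ on $\bigsqcup_N\PP^N$ given by the leading coefficient.
It vanishes on the divisors containing $\infty$. The set $U$ is the preimage of
$\{t\neq0\}$ under the finite map $\dv$, so it is finite over finitely many affine spaces of
monic polynomials. The singular points of $F$ lie in the closed unit disc if and only if
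$\dv(F)$ lies in the closed unit polydisc. This condition therefore defines an affinoid
$U_0$.

Let $Z\to M$ be as in the proof of Theorem~\ref{thm:main}. Choose $m$ and invariant sections
$s_1,\dots,s_n$ which generate $L_m=\beta^*\sO(m)\otimes\sO(m\Theta)$ on $Z$, and put
$f_i=s_i/t^m$. A point $F$ of $U_0$ lifts to a point $z\in Z(\sO)$, with $\sO$ finite over
$\ZZ_p$, and $t$ generates $z^*\beta^*\sO(1)$. By Theorem~\ref{thm:conservation}(2), $t^m$ has
valuation $m\,\dep(F)$ as a section of $z^*L_m$. The $s_i$ generate $z^*L_m$, which gives the
formula. The locus of depth $\leq s$ is then the Weierstrass domain of $U_0$ defined by the
inequalities $v(f_i)\geq-ms$.
\end{proof}

For $F=\pi_*\Lambda[1]$, depth zero means that the cover $\pi$ is \'etale at the generic point
of the special fiber, after a finite extension of the ground field (Lemma~\ref{lem:depth}). So
the case $s=0$ describes the covers with separable reduction by the integrality of finitely
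many functions, and the same functions work for all $p\neq\ell$.

\end{document}
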